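\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{openquestion}[theorem]{Open Question}
\renewcommand{\qedsymbol}{$\diamondsuit$}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\M{\mathcal{M}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\Hav{\mathsf{H}}
\def\Vav{\mathsf{V}}

\title{The converse to Veech's dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which translation surfaces satisfy Veech's dichotomy, and we find a convex pentagon which satisfies it without having the lattice property.
\end{abstract}
\maketitle

Much of the interest in the lattice property comes from Veech's theorem that a translation surface with this property has \emph{optimal dynamics}: in each direction, the straight-line flow is either periodic or uniquely ergodic \cite{V}. Here we find all translation surfaces with optimal dynamics.

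The answer involves two notions. Write $G=SL(2,\R)$. The orbit closure $\overline{GX}$ of a translation surface $X$ has \emph{rank one} if every small deformation within it preserves the absolute periods, up to the action of $G$. We say $X$ has a \emph{bottleneck} if there are surfaces $g_nX\in GX$ of bounded diameter, each divided into two regions of area bounded away from zero by curves whose total length tends to zero. Recall also that $X$ is \emph{completely periodic} if every direction containing a cylinder is periodic.

\begin{theorem}\label{thm:main}
A translation surface has optimal dynamics if and only if its orbit closure has rank one and it has no bottleneck. Every other completely periodic surface has uncountably many directions in which the flow is minimal but not ergodic.
\end{theorem}

When there is only one singular point, a rank one orbit closure is a single closed orbit. Closed orbits consist of lattice surfaces by Smillie's theorem \cite{SW04}. This gives a converse to Veech's theorem in every genus.

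\begin{corollary}
A translation surface with one singular point has optimal dynamics if and only if it has the lattice property.
\end{corollary}

For billiards, on the other hand, the converse is false. Let $P$ be the union of three copies of the triangle with angles $(\frac{\pi}{4},\frac{\pi}{3},\frac{5\pi}{12})$, obtained by successive reflections in sides through the vertex of angle $\frac{\pi}{4}$. This is a convex pentagon with angles $(\frac{3\pi}{4},\frac{\pi}{3},\frac{5\pi}{6},\frac{2\pi}{3},\frac{5\pi}{12})$. Place it with one side horizontal.

\begin{theorem}\label{thm:pentagon}
The pentagon $P$ has optimal dynamics and does not have the lattice property. A billiard path in $P$ which avoids the vertices is periodic if its initial slope lies in $\Q(\sqrt3)\cup\{\infty\}$, and is uniformly distributed otherwise.
\end{theorem}

\section{Historical Remarks}

Few polygons are known to have the lattice property; see Hooper \cite{H} for the triangles. It is natural to ask whether optimal dynamics can arise in any other way. The closest earlier results are these.
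\begin{enumerate}
\item In genus two, optimal dynamics implies the lattice property (McMullen \cite{Mc05}). Every other genus two surface has uncountably many minimal non-ergodic directions (Cheung and Masur \cite{CM}).
\item Certain covers of lattice surfaces, branched over a single non-periodic point, have optimal dynamics without the lattice property (Smillie and Weiss \cite{SW08}).
\item Other branched covers have minimal non-ergodic directions even though all their non-minimal directions are periodic (Cheung, Hubert and Masur \cite{CHM}).
\item Rank one implies complete periodicity, while almost every surface in an orbit closure of higher rank fails to be completely periodic (Wright \cite{W}).
\end{enumerate}
Cohen \cite{C} searched for a billiard table realizing the construction in (2) and found none. Our pentagon uses a different mechanism, namely branching over several periodic points. A related converse, concerning parabolic directions, is due to Gottlieb Fenves \cite{GF}.

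The statement about almost every surface in (4) says nothing about a given polygon, whereas Theorem \ref{thm:main} applies to every surface. For instance, Larsen, Norton and Zykoski \cite{LNZ}, using a criterion of Mirzakhani and Wright \cite{MW18}, proved that the rank exceeds one for all rational triangles with an angle larger than $\frac{2\pi}{3}$, apart from six families and seven further triangles. None of these higher rank triangles has optimal dynamics.

We obtain non-ergodic directions as limits of nearly equal partitions of the surface. This method goes back to Masur and Smillie \cite{MS}, and was combined with irrational twisting in \cite{CM} and \cite{CHM}. The idea of separating cylinders by making their moduli rationally independent comes from \cite{W}. Our proof of unique ergodicity adapts Masur's criterion \cite{Ma}.

Our non-lattice examples, like those in (2), are branched covers.

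\begin{openquestion}
Is every surface with optimal dynamics a branched cover of a surface with the lattice property?
\end{openquestion}

\section{Outline}

Section \ref{sect:background} collects the facts we need about orbit closures. Section \ref{sect:proof} proves Theorem \ref{thm:main}, first in higher rank and then in rank one. Section \ref{sect:pentagon} treats the pentagon, along with an infinite family of further examples.

\section{Background}\label{sect:background}

Theorem \ref{thm:main} is clear for tori, so we fix $X$ of genus at least two and set $\M=\overline{GX}$. Surfaces are scaled to have area one, and $|A|$ denotes the area of $A$. We write $u_t=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$.

A surface $Y$ with singular set $\Sigma$ has period coordinates $(x,y)$, the classes of $dx$ and $dy$ in $H^1(Y,\Sigma;\R)$. By \cite{EMM}, $\M$ is locally a finite union of branches, each the set of area one points in $E\times E$ for a linear subspace $E$. The points lying on several branches form a finite union of smaller orbit closures. We call the other points \emph{smooth}; they include all of $GX$. Let $p$ be the projection to absolute cohomology. The \emph{rank} of $\M$ is $\frac12\dim p(E)$, and we set $R=E\cap\ker p$.

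Two cylinders or saddle connections are \emph{$\M$-parallel} if they define proportional functionals on $E$. A \emph{class} is an equivalence class of $\M$-parallel cylinders, which we identify with its union. A smooth point is \emph{generic} if any two parallel saddle connections on it are $\M$-parallel. Generic points are dense.

Suppose $Y$ is horizontally periodic. Its cylinders $C_i$ have cores $\gamma_i$, circumferences $w_i$, heights $h_i$ and moduli $m_i=h_i/w_i$. Thus $y=\sum h_i\gamma_i^*$, where $\gamma_i^*$ counts signed crossings of $\gamma_i$. If $\rho$ is a function with constant value $\rho_i$ on each $C_i$, let $\rho y$ be the class of $\rho\,dy$. The surface $(x+t\rho y,y)$ is obtained by applying $u_{t\rho_i}$ to each $C_i$.

The \emph{rational hull} of a vector in $\R^k$ is the smallest subspace defined over $\Q$ which contains it. Call $\rho$ \emph{admissible} if $(\rho_im_i)$ lies in the rational hull of $(m_i)$. Kronecker's theorem gives the first of the following facts.

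\begin{enumerate}
\item[(A)] If $\rho$ is admissible, then each $(x+t\rho y,y)$ is a limit of surfaces $u_sY$ with $s\to\infty$, and each $C_i$ converges to $C_i$.
\item[(B)] If $\cC$ is a horizontal class, then $1_{\cC}y\in E$, and $\cC$ can be stretched without leaving $\M$. In rank one, every surface in $\M$ is completely periodic, and parallel cylinders are $\M$-parallel. In higher rank, some surface in $\M$ has two horizontal cylinders which are not $\M$-parallel \cite{W}.
\item[(C)] As $\cC$ ranges over all horizontal classes on surfaces in $\M$, only finitely many ratios $w_i/w_j$ occur, and only finitely many subspaces
$\{(\rho_im_i):\rho\text{ is supported on }\cC,\ \rho y\in E\}$
occur. This is the Cylinder Finiteness Theorem of \cite{MW17}.
\item[(D)] Every surface of a given genus has a cylinder of uniformly bounded circumference \cite{Vo}. If the diameters of a sequence of such surfaces tend to infinity, they contain cylinders with circumferences tending to zero \cite{MS}.
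\end{enumerate}

\section{The Proof}\label{sect:proof}

Theorem \ref{thm:main} is the combination of Lemmas \ref{lem:higher}, \ref{lem:sufficient} and \ref{lem:necessary}. Two of these produce non-ergodic directions, and we begin with the device they share.

A \emph{configuration} is a smooth point $Y\in\M$ together with finitely many subsets of $Y$. Each subset is a union of $\M$-parallel cylinders or the complement of such a union, so it is invariant under the flow in the direction of those cylinders. We require at least two directions to occur. The \emph{defect} is the largest area of the symmetric difference of two of the subsets. Since cylinders persist, a configuration deforms with its surface, and the defect is continuous.

A \emph{step} from one configuration to another is an affine homeomorphism with derivative in $G$ carrying one of the subsets of the first, with its defining cylinders, to one of the subsets of the second. The \emph{cost} of a chain of steps is the sum of the defects of its configurations. We say $c'$ can be \emph{reached} from $c$ at cost $\kappa$ if chains of cost less than $\kappa$ starting at $c$ end arbitrarily near $c'$. A chain deforms with its first term. Hence reaching is transitive, and costs add.

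\begin{lemma}\label{lem:cantor}
Let $X$ be completely periodic and let $b>0$. Suppose that for each small $\epsilon>0$ we have a nonempty open set $\cG_\epsilon$ of configurations whose subsets have areas in $[b,1-b]$. Suppose that from any member of $\cG_\epsilon$ whose surface lies in $GX$, a member of every $\cG_\eta$ can be reached at cost $\epsilon$. Then $X$ has uncountably many minimal non-ergodic directions.
\end{lemma}

\begin{proof}
Pull back the members of $\cG_{2^{-j}}$ lying over $GX$ to $X$. Call any of the resulting subsets $A$, together with its direction $\theta$, a pair of level $j$. Such pairs exist because $GX$ is dense in $\M$.

Given a pair $(A,\theta)$ of level $j$, take a chain of cost less than $2^{-j}$ from its configuration into $\cG_{2^{-j-1}}$. Choose a subset in the last configuration whose direction on $X$ is not $\theta$. The direction $\theta$ is periodic. By (A), arbitrarily large shears in this direction return the first surface arbitrarily near itself and preserve $A$. Follow such a shear by the deformed chain. This gives pairs $(A',\theta')$ of level $j+1$ with $|A\triangle A'|<2^{-j}$, where $\theta'\neq\theta$ is arbitrarily close to $\theta$.

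Starting at a high level, we can therefore build a binary tree of pairs along whose branches the directions converge to distinct limits. Along each branch the subsets converge in measure to a set of area strictly between $0$ and $1$. The flow at a fixed time depends continuously in measure on the direction, so this set is invariant in the limiting direction. Only countably many directions are not minimal, since each of those contains a saddle connection.
\end{proof}

We now turn to higher rank. The next lemma converts a small vertical perturbation into a large horizontal one.

\begin{lemma}\label{lem:drift}
Let $Y=(x,y)$ be horizontally periodic, let $\xi\in H^1(Y,\Sigma;\R)$, and put $r_i=\xi(\gamma_i)/w_i$. Consider the surfaces $u_{\tau/s}(x,y+s\xi)$.
\begin{enumerate}
\item Fix $\tau>0$ such that $x+\tau\xi$ is positive on the rightward horizontal saddle connections. As $s\to0$, these surfaces accumulate on the surface $Y_\tau$ with the same cylinder diagram as $Y$, real periods $x+\tau\xi$, and heights $h_i/(1+\tau r_i)$.
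\item Let $S$ be the union of the cylinders on which $r_i$ takes a given value. As $s,\tau\to0$, these surfaces accumulate on every $(x+t1_Sy,y)$.
\end{enumerate}
In both cases each $C_i$ converges to $C_i$.
\end{lemma}

\begin{proof}
A horizontal saddle connection $\beta$ of $Y$ acquires holonomy $((x+\tau\xi)(\beta),s\xi(\beta))$. The core $\gamma_i$ acquires holonomy $w_i(1+\tau r_i,sr_i)$. A saddle connection $\beta_i$ crossing $C_i$ once acquires holonomy
$$\big((x+\tau\xi)(\beta_i)+\tau h_i/s,\ h_i+s\xi(\beta_i)\big).$$
Write
$$\frac{\tau}{s}\cdot\frac{m_i}{1+\tau r_i}=k_i+\phi_i,$$
with $k_i$ an integer and $\phi_i$ bounded. Then $\beta_i-k_i\gamma_i$ has holonomy
$$\Big((x+\tau\xi)(\beta_i)+\phi_iw_i(1+\tau r_i),\ \frac{h_i}{1+\tau r_i}+O(s)\Big).$$
So the accumulation points are the twists of $Y_\tau$ by the vectors $(\phi_i)$ in the rational hull of $(m_i/(1+\tau r_i))$. Taking $\phi=0$ proves (1).

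The functions $1/(1+\tau r)$ of $\tau$, for distinct $r$, are linearly independent. Hence for all but countably many $\tau$, a rational relation among the numbers $m_i/(1+\tau r_i)$ holds separately on each level set of $r$. The hull then contains the vector equal to $m_i$ on $S$ and zero elsewhere. Let $\tau\to0$ through such values to obtain (2).
\end{proof}

On a surface which is both horizontally and vertically periodic, let $\Hav$ and $\Vav$ be the operators averaging a function over the horizontal and vertical cylinders. We use primes for the data of vertical cylinders. If $\xi=\rho'x$ in Lemma \ref{lem:drift}, then $r=\Hav\rho'$. To start using that lemma we need this function to be non-constant, and arithmetic provides that.

\begin{lemma}\label{lem:arithmetic}
There is an $N=N(X)$ with the following property. Suppose $Y\in GX$ is horizontally and vertically periodic, with $m_im'_j>N^2$ for some $i,j$. Then either $\Vav\rho$ is non-constant for an admissible horizontal $\rho$, or $\Hav\rho'$ is non-constant for an admissible vertical $\rho'$.
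\end{lemma}

\begin{proof}
The cross products of absolute periods of $X$ generate a finitely generated subgroup of $\R$, which contains $w_iw'_j$. Choose an integer $N>0$ which multiplies every algebraic number in this group into an algebraic integer.

Suppose all the averages are constant. Approximate $(m_i)$ by a rational vector in its hull and rescale. This gives $\rho$ near $1$ with $\Vav\rho=1$ for which the $\rho_im_i$ are commensurable. Multiplying the horizontal heights by $\rho$ changes neither the circumferences nor the area. Do the same vertically. We may thus assume that $m_i=\mu q_i$ and $m'_j=\mu'q'_j$ with $q_i,q'_j$ positive rationals, while keeping $w_iw'_j$ and the inequality.

Let $n$ be the intersection matrix of the cores, and let $Q,Q'$ be the diagonal matrices with entries $q_i,q'_j$. As in the construction of Thurston and Veech,
\begin{equation}\label{eq:TV}
w=\mu'nQ'w',\qquad w'=\mu\,n^TQw.
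\end{equation}
So $\lambda=1/(\mu\mu')$ is the Perron eigenvalue of the irreducible rational matrix $nQ'n^TQ$. This matrix is conjugate to a positive semidefinite one, so the Galois conjugates of $\lambda$ lie in $[0,\lambda]$. The ratios $w_i/w_k$ lie in the totally real field $\Q(\lambda)$. Hence all conjugates of the area $|C_i|=q_iw_i^2/\sum q_kw_k^2$ lie in $[0,1]$, and likewise for $|C'_j|$. Since
$$(w_iw'_j)^2=\frac{\lambda\,|C_i|\,|C'_j|}{q_iq'_j},$$
every conjugate of $w_iw'_j$ has absolute value at most $(m_im'_j)^{-1/2}<1/N$. This is impossible, because $Nw_iw'_j$ is a nonzero algebraic integer.
\end{proof}

Our configurations in higher rank resemble an L-shaped table. Let $\cC$ and $\cD$ be disjoint classes on a smooth point of $\M$, with different directions. Apply $G$ to make them horizontal and vertical. We call them a \emph{pair of arms} if the following conditions hold, and also hold with the roles exchanged.
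\begin{enumerate}
\item[(a)] Every nonsingular horizontal trajectory outside $\cC$ meets $\cD$.
\item[(b)] Every horizontal saddle connection not crossing $\cD$ is $\M$-parallel to $\cC$.
\end{enumerate}
Let $K$ be the complement of $\overline{\cC}\cup\overline{\cD}$. By (a), horizontal separatrices cut $K$ into finitely many rectangles running from $\partial\cD$ to $\partial\cD$. By (b), this decomposition persists nearby. Thus being a pair of arms is an open condition.

\begin{lemma}\label{lem:arms}
If $X$ is completely periodic and $\M$ has rank at least two, some surface in $\M$ has a pair of arms.
\end{lemma}

\begin{proof}
Perturbing the surface provided by (B) gives two disjoint classes with different directions. Let $\cD$ be one of them, and work in a small open set where its cylinders persist. By (B), some positive combination $\delta$ of the crossing numbers with the cores of $\cD$ lies in $E$.

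Let $\cC$ be a class on a generic surface in this open set, disjoint from $\cD$ and not parallel to it. Make $\cC$ horizontal. Let $B=B(\cC,\cD)$ be the closure of the union of the horizontal trajectories meeting $\cD$. This is a subsurface bounded by horizontal saddle connections. By genericity it persists nearby, along with its decomposition by first returns to $\cD$. We claim that
\begin{equation}\label{eq:B}
1_By\in E.
\end{equation}
On nearby surfaces in $GX$, the direction of $\cC$ is periodic, and $B$ is the union of the cylinders in this direction on whose cores $\delta$ is nonzero. This is a union of classes, so \eqref{eq:B} holds there by (B). By continuity it holds on all nearby surfaces.

Choose the generic surface and $\cC$ to maximize the number of triangles in a triangulation of $B$ by saddle connections, and then the number of cylinders in $\cC$. We claim $B\cup\overline{\cC}$ is the whole surface. If not, the remainder contains a cylinder on a nearby surface in $GX$, and hence on a nearby generic surface. Its class $\cC_2$ is not horizontal, by the second maximality condition. By \eqref{eq:B}, no core or saddle connection parallel to $\cC_2$ enters the interior of $B$. So $\cC_2$ is disjoint from $\cD$ and not parallel to it. Moreover, each component of $\operatorname{int}B\smallsetminus\Sigma$ meets $\cD$ and misses the boundary of $B(\cC_2,\cD)$. Therefore $B\subset B(\cC_2,\cD)$. The inclusion is strict because the boundaries have different directions. This contradicts the first maximality condition.

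Now repeat the argument in a smaller open set, holding $\cC$ fixed. We obtain a generic surface and a class $\cD_2$ for which $B(\cD_2,\cC)\cup\overline{\cD_2}$ is everything. It remains to check that $B'=B(\cC,\cD_2)$ equals $B(\cC,\cD)$.

The boundary saddle connections of $B'$ are $\M$-parallel to $\cC$, so $\delta$ vanishes on them and they do not cross $\cD$. Each cylinder of $\cD$ is therefore inside or outside $B'$. Since $1_{B'}y\in E$, they all lie on the same side. Trajectories in $B'$ meet $\cD$, so they all lie inside, and $B'=B(\cC,\cD)$. Thus $(\cC,\cD_2)$ satisfies (a) in both orders, and genericity gives (b).
\end{proof}

\begin{lemma}\label{lem:higher}
If $X$ is completely periodic and $\M$ has rank at least two, then $X$ has uncountably many minimal non-ergodic directions.
\end{lemma}

\begin{proof}
Given a pair of arms, divide the length of the longest horizontal segment in $K$ by the least horizontal distance across a cylinder of $\cD$. Do the same with the roles exchanged, and call the larger ratio the \emph{size}. If the size is less than $\epsilon$, every union $S$ of horizontal trajectories outside $\cC$ satisfies
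\begin{equation}\label{eq:size}
|S\smallsetminus\cD|\le\epsilon\,|S\cap\cD|.
\end{equation}
We regard the pair as a configuration whose subsets are $\cC$ and the complement of $\cD$. Its defect is $|K|<\epsilon$.

For $\epsilon<\frac1{10}$, let $\cG_{12\epsilon}$ consist of the pairs of arms of size less than $\epsilon$, with $|\cC|,|\cD|>\frac14$, such that $m_im'_j>N^2$ for some cylinder of $\cC$ and some cylinder of $\cD$. This set is open. It is nonempty, because we can stretch both arms from Lemma \ref{lem:arms}. Take a member with surface $Y\in GX$. Both of its directions are periodic.

Call a function $\rho$, constant on horizontal cylinders, \emph{available in $k$ steps} if the configuration on $(x+t\rho y,y)$ can be reached at cost $2k\epsilon$ for all small $t$. Use the same term vertically. We have three rules, each of which also holds with the directions exchanged.
\begin{itemize}
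\item Admissible functions are available in one step, by (A).
\item If a vertical $\rho'$ is available, then the indicator of each level set of $\Hav\rho'$ is available in one more step, by Lemma \ref{lem:drift}(2).
\item If $\rho'$ is available, then $\rho'x\in E$, so $\Hav\rho'$ is constant on $\cC$.
\end{itemize}

By Lemma \ref{lem:arithmetic} and symmetry, we may assume $\Hav\rho'$ is non-constant for an admissible $\rho'$. It has a nonempty level set $S$ disjoint from $\cC$, and $1_S$ is available. Let $\cD^+$ be the level set of $\Vav1_S$ containing $\cD$. The value there is $|S\cap\cD|/|\cD|$, so \eqref{eq:size} gives $|\cD^+\smallsetminus\cD|\le\epsilon|\cD|$. Consequently $\Hav1_{\cD^+}$ is at most $4\epsilon$ on $\cC$, while it is at least $1/(1+\epsilon)$ elsewhere. So $\cC$ is one of its level sets. Finally, $\cD$ is the zero set of $\Vav1_{\cC}$, by (a). We have shown that
$$\rho',\quad 1_S,\quad 1_{\cD^+},\quad 1_{\cC},\quad 1_{\cD}$$
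are available in $1,2,3,4,5$ steps respectively.

Apply Lemma \ref{lem:drift}(1) with $\xi=1_{\cD}x$ and any $\tau>0$. The surface $Y_\tau$ is made of the same pattern of rectangles as $Y$. The arm $\cD$ is widened by the factor $1+\tau$, and the arm $\cC$ is unchanged. Every other horizontal cylinder has its height divided by at least $1+\tau/2$.

The path $Y_\tau$ is analytic and lies in $\M$. So it stays in the branch $E\times E$ and is smooth for all but countably many $\tau$. At these parameters $(\cC,\cD)$ is a pair of arms, reached at cost $12\epsilon$. Its size tends to zero as $\tau\to\infty$, and the areas and moduli of the arms do not decrease. Lemma \ref{lem:cantor} applies.
\end{proof}

For the rest of this section $\M$ has rank one. We first describe its surfaces of bounded diameter.

\begin{lemma}\label{lem:thick}
Let $Y_n\in\M$ be smooth points of bounded diameter. After passing to a subsequence and applying a bounded sequence in $G$, the following hold.
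\begin{enumerate}
\item Each $Y_n$ is horizontally and vertically periodic. The circumferences converge to positive limits and the heights converge. Call a cylinder \emph{thick} if its limiting height is positive, and \emph{thin} otherwise.
\item On each $Y_n$ there is a class $y_0=\sum a_i\gamma_i^*\in y+R$, with $a_i>0$ for thick cylinders and $a_i=0$ for thin ones, such that the $a_i/w_i$ are commensurable. There is a similar class $x_0\in x+R$.
\item Form a graph on the thick cylinders of both directions by joining those which overlap. This graph is independent of $n$. It is disconnected if and only if the $Y_n$ can be divided as in the definition of a bottleneck.
\end{enumerate}
\end{lemma}

\begin{proof}
By (B), (C) and (D), there is a periodic direction whose circumferences are bounded and comparable. They are bounded below, since otherwise some cylinder would be very tall. Stretch this direction by a large fixed factor and apply (D) again, to find a second such direction. A cylinder has area at most the absolute cross product of its core with any core crossing it. So the angle between the two directions is bounded below. This gives (1).

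The subspace in (C) is rational: apply (A) to the surfaces $(x,\rho y)\in\M$ with $\rho$ near $1$. We may assume it is independent of $n$. It then contains the limiting vector of moduli, and so a nonnegative rational vector with the same support. Let $y_0\in E$ be the corresponding class. It has zero intersection with $y$, and $\dim p(E)=2$, so $p(y_0)$ is a multiple of $p(y)$. Pairing with $x$ shows the multiple is positive. Rescaling gives (2).

Pass to a subsequence on which the graph is constant. If it is disconnected, consider the union of the cylinders in one component. Its area is bounded away from $0$ and $1$. Its boundary consists of the parts of the boundaries of thick cylinders which lie across thin cylinders, and these have length tending to zero. Conversely, suppose the $Y_n$ are divided by short curves. By the isoperimetric inequality, each thick cylinder lies almost entirely in one region. Overlapping thick cylinders share a rectangle of definite area, so they lie in the same region. Both regions occur, so the graph is disconnected.
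\end{proof}

\begin{lemma}\label{lem:sufficient}
If $\M$ has rank one and $X$ has no bottleneck, then $X$ has optimal dynamics.
\end{lemma}

\begin{proof}
Suppose the vertical direction is not periodic, and let $X_t=\operatorname{diag}(e^t,e^{-t})X$. By (B), (C) and the cross product bound above, all sufficiently short cylinders on a surface in $\M$ are parallel. If the diameter of $X_t$ tended to infinity, (D) would supply short cylinders for all large $t$. Their direction on $X$ would be locally constant in $t$, hence constant, hence vertical. This is impossible. So we can apply Lemma \ref{lem:thick} to surfaces $X_{t_n}$ with $t_n\to\infty$, and the graph is connected.

Let $f$ be continuous on $X$, with vertical Birkhoff average $\bar f$. An embedded square of fixed side in $X_{t_n}$, with sides parallel to the axes, is a long narrow rectangle in $X$. The averages of $f$ over its vertical segments agree up to $o(1)$. By the mean ergodic theorem they also agree with $\bar f$ up to $o(1)$, off a set of area $o(1)$. Outside a set of arbitrarily small area, a thick cylinder is covered by boundedly many overlapping squares. So $\bar f$ is asymptotically constant on each thick cylinder. Since the graph is connected, $\bar f=\int f$ almost everywhere.

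Now let $z$ be a typical point for any ergodic measure $\nu$. One of the two periodic directions on $X_{t_n}$ is uniformly transverse to the flow. The orbit of $z$ cannot return to a thin cylinder in this direction without crossing a thick one. Indeed, in the notation of Lemma \ref{lem:thick}, closing up such an orbit segment would give a closed curve on which $y$ is nonzero and $y_0$ vanishes, although $y-y_0\in R$.

Thus within bounded time on $X_{t_n}$, the orbit passes through the center of an embedded square of definite side. The average of $f$ over this segment tends to $\int f$ by the previous argument. It also tends to $\int f\,d\nu$, because the segment is a definite fraction of an initial piece of the orbit. Hence $\nu$ is area measure.
\end{proof}

\begin{lemma}\label{lem:necessary}
If $\M$ has rank one and $X$ has a bottleneck, then $X$ has uncountably many minimal non-ergodic directions.
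\end{lemma}

\begin{proof}
We will show that any sufficiently narrow neck can be narrowed as much as we like at small cost.

\emph{Step 1: a family of surfaces.} Perturb the surfaces exhibiting the bottleneck to be generic, apply Lemma \ref{lem:thick}, and fix one of them. By genericity, $R$ vanishes on its horizontal and vertical saddle connections. So each element of $R$ is a combination of the horizontal classes $\gamma_i^*$, and also of the vertical ones.

Let $\Omega$ be the set of $\xi=(\xi_1,\xi_2)\in R\times R$ for which $x_0+\xi_1$ and $y_0+\xi_2$ assign positive heights to all the vertical and horizontal cylinders. This is a product of nonempty open convex sets, with $0$ in its closure. Each $\xi\in\Omega$ gives a surface
$$Y(\xi)=(x_0+\xi_1,\ y_0+\xi_2)\in\M$$
made from a fixed pattern of rectangles. These surfaces have the same absolute periods, and their $G$-orbits fill an open subset of a branch of $\M$.

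At $\xi=0$, glue each surviving rectangle to the next surviving one along each cylinder. This gives a disconnected surface $Y(0)$, on which we mark the limits of singular points. As $\xi\to0$, compact sets avoiding the marked points embed almost isometrically in $Y(\xi)\smallsetminus\Sigma$. In particular, cylinders of $Y(0)$ persist.

After applying a diagonal matrix, we may assume the horizontal moduli of $Y(0)$ are rational. Twisting in the two directions gives affine automorphisms of $Y(0)$ which preserve its components and marked points. Their derivatives generate a group
$$\Gamma=\left\langle\begin{pmatrix}1&\mu\\0&1\end{pmatrix},\begin{pmatrix}1&0\\\mu'&1\end{pmatrix}\right\rangle,\qquad \mu\in\Q,\quad\mu\mu'\neq0.$$

\emph{Step 2: more directions.} For $v=(v_1,v_2)$, write $\xi_v=v_1\xi_2-v_2\xi_1$. Let $v=ge_1$ with $g\in\Gamma$. The images of the horizontal cylinders of $Y(0)$ persist on $Y(\xi)$ for small $\xi$. The class $v_1y_0-v_2x_0$ is the sum of their crossing numbers, with weights $a_i$. By (B), the direction $v$ is periodic on $Y(\xi)$. Give its remaining cylinders weight $a_i=0$, and measure all circumferences $w_i$ on $g^{-1}Y(\xi)$.

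An element of $R$ is a function on $\Sigma$ modulo constants. Call $\xi$ \emph{regular} for $v$ if $\xi_v$ separates every pair of singular points which $R$ separates. Since $\xi_v$ vanishes on saddle connections in direction $v$, regularity implies that all of $R$ does. The cylinder decomposition is then constant near $\xi$. Define the injective linear map
$$L_v:\R\oplus R\to\R^k,\qquad L_v(\alpha,\zeta)=\Big(\frac{\alpha a_i+\zeta(\beta_i)}{w_i}\Big)_i,$$
where $\beta_i$ is a saddle connection crossing the $i$th cylinder once. The vector of moduli is $L_v(1,\xi_v)$, and the image of $L_v$ is the subspace in (C). The number $\zeta(\beta_i)$ depends only on the endpoints of $\beta_i$. So by (C), only finitely many maps $L_v$ occur as $v$ and $\xi$ vary. Let $\ell$ be their number.

We choose a set $F\subset\Gamma e_1$ of $9\ell$ vectors, with distinct directions which are neither horizontal nor vertical, as follows.
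\begin{itemize}
\item If $\mu'\in\Q$, we require that no six of them lie on a conic. This is possible because $\Gamma$ is Zariski dense in $SL_2$.
\item If $\mu'\notin\Q$, fix a field automorphism $\sigma$ of $\mathbb C$ which moves $\mu'$. The pairs $(g,\sigma g)$ are Zariski dense in $SL_2\times SL_2$, since the logarithms of the two generators generate its Lie algebra. So we can require that no nonzero polynomial $\Phi(v,v')$, affine in each of $v$ and $v'$, vanishes at nine of the points $(v,\sigma v)$ with $v\in F$.
\end{itemize}

Let $V=F\cup\{e_1,e_2\}$, and fix a component of $Y(0)$. For $v\in V$, let $A_v\subset Y(\xi)$ be the union of the cylinders in direction $v$ which come from this component. These sets form a configuration. Their areas stay away from $0$ and $1$, and the defect tends to zero as $\xi\to0$.

\emph{Step 3: a common space of twists.} Start with a small $\xi^0$, regular for all $v\in V$, such that $Y(\xi^0)\in GX$. For $\xi$ near $\xi^0$, fact (A) shows that the rational hull of the moduli in direction $v$ lies in the image of $L_v$. It therefore has the form
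$$L_v\big(\R(1,\xi_v)+Z_v\big)$$
for a subspace $Z_v\subset R$. For small $\zeta\in Z_v$, one step reaches $(\xi_1+v_1\zeta,\ \xi_2+v_2\zeta)$.

The rational hull of almost every point of an affine subspace contains that subspace. So for almost every $\zeta$, this step preserves $Z_v$ and replaces each other $Z_{v'}$ by a space containing $Z_{v'}+Z_v$. After at most $|V|\dim R$ such steps, all the $Z_v$ equal one space $Z$. The resulting point $\xi$ lies in $\xi^0+Z\times Z$ and is as near $\xi^0$ as we like.

\emph{Step 4: $\xi$ lies in $Z\times Z$.} Some nine vectors $v\in F$ have the same map $L_v$. Use it to identify $\R\oplus R$ with a subspace of $\R^k$. Then $e=(1,0)$ is a rational vector, and
$$S_v=\R(e+\xi_v)+Z$$
is a rational subspace for these nine $v$.

Suppose $\mu'\notin\Q$. Let $z$ be the wedge of a basis of $Z$. The polynomial
$$\Phi(v,v')=(e+\xi_v)\wedge\big(e+(\sigma\xi)_{v'}\big)\wedge\sigma z$$
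vanishes at the nine points $(v,\sigma v)$, so it vanishes identically. Taking $v'=\sigma v_0$ for one of the nine vectors $v_0$, we find that $e+\xi_v\in S_{v_0}$ for all $v\in\R^2$. Hence $\xi_1,\xi_2\in S_{v_0}\cap R=Z$.

Suppose instead that $\mu'\in\Q$ and $\xi\notin Z\times Z$. For rational $v$, invariance of $S_v\otimes\mathbb C$ under a given automorphism of $\mathbb C$ is expressed by equations of degree at most two in $v$. By the choice of $F$, the space $S_v$ is rational for every $v\in\Q^2$. When $\xi_v\notin Z$, we have $Z=S_0\cap S_v$, so $Z$ is rational. Modulo $Z$, the identity $2e=(e+\xi_v)+(e-\xi_v)$ then splits a rational vector along two distinct rational lines. It follows that $\xi_1$ and $\xi_2$ are rational modulo $Z$.

Rational points $\eta$ are therefore dense in $\xi+Z\times Z$. For such $\eta$ near $\xi$, the surface $Y(\eta)$ has rational moduli in two rational directions. By \eqref{eq:TV}, it is an affine image of a square-tiled surface. So the plane spanned by its classes $x$ and $y$ is rational in $H^1(Y,\Sigma;\R)$. These planes span
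$$W=\operatorname{span}(x_0+\xi^0_1,\ y_0+\xi^0_2)\oplus Z,$$
which is thus rational too. This says that $Y(\xi^0)$ covers a torus, and that each integral relative cycle annihilated by $Z$ has torsion holonomy on that torus. These conditions persist on the orbit closure, so $R=Z$. This contradicts $\xi\notin Z\times Z$.

\emph{Step 5: narrowing the neck.} Let $0<s<1$. Since $\xi_1\in Z$, one horizontal step reaches $Y(s\xi_1,\xi_2)$. For almost every $s$, the rational hull of its vertical moduli contains that of $Y(\xi)$. Since $\xi_2\in Z$, one vertical step then reaches $Y(s\xi)$. Both surfaces are smooth points for almost every $s$, and $s\xi$ is regular.

We have used at most $|V|\dim R+2$ steps, through parameters of size $O(\|\xi^0\|)$. So the cost tends to zero with $\xi^0$, uniformly in $s$. Lemma \ref{lem:cantor} now applies, with $\cG_\epsilon$ the set of configurations on smooth points $gY(\xi)$ for which $\xi$ is regular and sufficiently small.
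\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:sufficient} shows that the two conditions are sufficient. If either fails and $X$ is completely periodic, Lemma \ref{lem:higher} or Lemma \ref{lem:necessary} gives uncountably many minimal non-ergodic directions. If $X$ is not completely periodic, then some direction containing a cylinder is neither periodic nor ergodic.
\end{proof}

\section{The pentagon}\label{sect:pentagon}

For branched covers there is a simple way to exclude bottlenecks.

\begin{lemma}\label{lem:cover}
Let $X$ be a branched translation cover of a lattice surface $Y$. Suppose that whenever $g_nY$ and its branch points converge, there is a totally ramified branch point whose limit differs from the limits of all the others. Then $X$ has optimal dynamics.
\end{lemma}

\begin{proof}
The orbit closure of $X$ consists of covers of surfaces in $GY$, so it has rank one. If $g_nX$ has bounded diameter, so does $g_nY$. Since $Y$ is a lattice surface, we may assume that $g_nY$ and its branch points converge. Remove small discs about the limiting branch points and the singular points. The preimage of what remains is connected, because one of the boundary circles has connected preimage. Only finitely many covers of this compact region occur, so these preimages satisfy a uniform isoperimetric inequality. The area removed is as small as we like. Thus $X$ has no bottleneck.
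\end{proof}

For example, take a double cover of a torus branched over three torsion points and one non-torsion point. It has optimal dynamics by Lemma \ref{lem:cover}, and it is not a lattice surface by \cite{GJ}. Its genus is three, which is the least possible by \cite{Mc05}.

\begin{proof}[Proof of Theorem \ref{thm:pentagon}]
Let $Y$ be the unfolding of the triangle $(\frac{\pi}{4},\frac{\pi}{3},\frac{5\pi}{12})$. It has the lattice property \cite{V}. The altitudes from the largest angle cut $Y$ into three squares and four equilateral triangles, with every edge separating a square from a triangle. We scale the edges to have length one. All their vertices are the single singular point. The involution of $Y$ with derivative $-I$ fixes the three centers of squares and exchanges the four centers of triangles in pairs.

The pentagon has the same dihedral group as the triangle, so its unfolding $X$ covers $Y$ with degree three. The angle $\frac{3\pi}{4}$ makes the cover totally ramified over the centers of the squares. The angle $\frac{2\pi}{3}$ gives one simple ramification point over the center of each triangle. There is no other branching.

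In any limit of affine images of $Y$, the three fixed centers remain distinct. If the center of a triangle converges to one of them, then so does its partner under the involution. There are only two pairs, so one of the three fixed centers is left alone. By Lemma \ref{lem:cover}, $X$ has optimal dynamics.

Next place one of the equilateral triangles with vertices $(0,0)$, $(1,0)$ and $(\frac12,\frac{\sqrt3}{2})$. Follow the strip $0<y<\frac12$ leftward from its vertical axis. The strip crosses a square, then the triangle with vertices $(0,0)$ and $(-\frac{\sqrt3}{2},\pm\frac12)$, and then reaches the vertical midline of a second square. Both vertical lines are fixed by the same reflection of $Y$. So the strip and its mirror image form a cylinder of height $\frac12$, with the singular point on both boundaries.

The only branch point inside this cylinder is the center of the first triangle, at height $\frac{\sqrt3}{6}$. Hence $X$ has horizontal cylinders of heights $\frac{\sqrt3}{6}$ and $\frac12-\frac{\sqrt3}{6}$ with commensurable circumferences. Their moduli are incommensurable. Parallel cylinders on a lattice surface have commensurable moduli \cite{V}, so $X$ is not a lattice surface.

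Finally, $X$ and $Y$ have the same periodic directions. The periods of $Y$ lie in $\Q(\sqrt3)^2$, and $\Q(\sqrt3)$ is its trace field. For a lattice surface with periods in its real quadratic trace field, the periodic slopes are exactly the elements of that field together with $\infty$ \cite[Theorem A.1]{Mc03}. This set of slopes is preserved by rotation through $\frac{\pi}{12}$, so it does not matter which side of $P$ is horizontal.
\end{proof}

The same argument gives infinitely many non-convex examples. For odd $n\ge5$, join three reflected copies of the right triangle with an angle $\frac{\pi}{n}$ around the right angle. The unfolding of this pentagon is a triple cover of Veech's double regular $n$-gon. It is totally ramified over the $n$ edge midpoints, which are fixed by the involution. It is otherwise branched only over the two centers, which the involution exchanges. So Lemma \ref{lem:cover} applies.

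With circumradius one, the cylinders parallel to an edge on the two sides of a ramified center have heights $\sin\frac{\pi}{2n}$ and $\frac12(\sin\frac{3\pi}{2n}-\sin\frac{\pi}{2n})$. Their circumferences are commensurable, and the ratio of the heights is the irrational number $\cos\frac{\pi}{n}$. Each of these pentagons therefore has optimal dynamics without the lattice property.

\end{document}
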